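# Fermi seas are PEPS of polynomial bond dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$, the ground state of every finite-range periodic free-fermion Hamiltonian on $N$ sites is within $\varepsilon$, in global norm, of a projected entangled-pair state (PEPS) of bond dimension $(N/\varepsilon)^{O(1)}$. Nothing is assumed about the gap, the filling or the shape of the Fermi surface, and polynomial growth is necessary. Without translation invariance, an inverse-polynomial gap gives bond dimension $N^{O(\log\log N)}\varepsilon^{-O(1)}$. The starting point is to treat a cut through the lattice as a low-rank update of the matrix sign function.

## 1. Problem and results

Let $\Lambda=(\mathbb Z/n\mathbb Z)^d$ with $n,d\ge2$, let $N=n^d$, and let $\mathcal H=\ell^2(\Lambda;\mathbb C^m)$. A Hermitian matrix $h$ on $\mathcal H$ has *range* $R$ if it couples only sites at distance at most $R$. Let $\Psi(h)$ be the normalized wedge product of its eigenvectors with negative eigenvalue. This is a ground state of $\sum h_{ab}c_a^\dagger c_b$, and the only one if $h$ is invertible.

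Write $\chi_\varepsilon(\Psi)$ for the least bond dimension of a fermionic PEPS $\Phi$ on $\Lambda$ with $\|\Phi-\Psi\|\le\varepsilon$. The question is whether $\chi_\varepsilon$ is polynomial for metals, whose Fermi surfaces make them violate the area law by a logarithm [8].

### Previous results

- In one dimension, logarithmic Rényi entropy bounds give polynomial bond dimension (Verstraete–Cirac [3]). Gaussian tensors cannot achieve this for the critical hopping chain (Franco-Rubio–Cirac [4]).
- In higher dimensions, entropy bounds alone do not suffice (Ge–Eisert [5]). Gibbs states have bond dimension $(N/\varepsilon)^{O(\beta)}$ [6]. A recent preprint gives a polynomial bound for uniformly gapped square-lattice Hamiltonians [7].
- For Fermi surfaces, Mortier, Schuch, Verstraete and Haegeman [9] observed numerically that the energy error decays as a power of the bond dimension. Haegeman et al. [10] gave rigorous wavelet circuits for the half-filled square lattice.
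- The strongest result I know is due to Cirac and Trivedi [11]. They prove $\chi_\varepsilon=\mathrm{poly}(N,1/\varepsilon)$ for uniformly gapped quadratic Hamiltonians in any dimension and for certain critical states. These include a specified half-filled ground state of the two-dimensional nearest-neighbour model, whose Fermi surface is a square. They ask whether such entanglement scaling together with translation invariance suffices in general.

### New results

**Theorem 1.** There is a constant $C=C(d,m,R)$ such that the following hold for all $n$ and all $0<\varepsilon\le\frac12$.

**(a) Periodic systems.** If $h$ is translation invariant and has range $R$, then
$$\chi_\varepsilon(\Psi(h))\le (N/\varepsilon)^C .$$

**(b) Arbitrary systems.** If $h$ has range $R$ and spectrum in $\{\Delta\le|\lambda|\le1\}$, then
$$\chi_\varepsilon(\Psi(h))\le (N/\varepsilon)^C\,(2/\Delta)^{C\log\log N}.$$

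**(c) Defects.** Let $h=h_0+V$, with $h_0$ as in (a) and $V$ Hermitian of rank $\rho$. If $h$ and $h_0$ have spectrum in $\{\Delta\le|\lambda|\le1\}$, then
$$\chi_\varepsilon(\Psi(h))\le (N/\varepsilon)^C\,(2/\Delta)^{C\rho}.$$

Part (a) settles the problem for finite-range periodic free fermions. It covers curved Fermi surfaces, van Hove singularities, Dirac and Weyl points and band crossings. Section 7 shows that it is optimal up to the value of $C$, proves a power law of the kind observed in [9], and adds pairing terms.

Part (b) allows arbitrary disorder. It is polynomial for $\Delta\ge N^{-1/\log\log N}$. For $\Delta=1/\mathrm{poly}(N)$ it misses polynomial by the factor $\log\log N$ in the exponent. These are representation theorems: I make no claim about contracting the PEPS or about interacting systems.

### Method

Beckermann, Cortinovis, Kressner and Schweitzer [1] show that the update $f(A+D)-f(A)$ is captured by a small rational Krylov space when $D$ has low rank. This is exact for rational $f$, and for other $f$ the error is governed by rational approximation.

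Cutting a cube out of the lattice is an update whose rank is proportional to the surface of the cube. Their principle therefore controls the singular values of the off-diagonal blocks of $\operatorname{sign}(h)$. Our main tool, Theorem 4, converts such block bounds into a non-Gaussian tensor network. Parts (b) and (c) use the principle directly. For (a) we apply Theorem 4 scale by scale, with explicit wave packets in place of rational Krylov bases.

Other borrowed ideas are the routing of hierarchical networks into a PEPS [13], branching renormalization [14], cluster expansions [6], and the interaction lists of the Greengard–Rokhlin fast multipole method. Bravyi and Gosset [18] applied rational approximation to fermionic ground states.

## 2. Preliminaries

Logarithms are to base 2, distances are in the maximum norm, $\|\cdot\|_1$ is the trace norm, and $\operatorname{sign}(0)=1$. Until Section 7 we assume $n=2^J$.

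We use fermionic tensor networks [12], in which wires are $\mathbb Z_2$-graded spaces and tensors have definite parity. A PEPO is the operator version of a PEPS. A wire has *$b$ bits* if its space embeds in $(\mathbb C^{1|1})^{\otimes b}$, so dimension $\chi$ needs at most $\lceil\log\chi\rceil+1$ bits. Splitting wires into one-bit strands, rerouting them through identity tensors and merging nodes do not change the value of a network. Bond dimensions multiply under products of PEPOs and add under sums.

For a linear map $T$ of one-particle spaces, put
$$\Gamma(T)(v_1\wedge\dots\wedge v_k)=Tv_1\wedge\dots\wedge Tv_k .$$
The map $\Gamma$ is multiplicative and turns direct sums into graded tensor products. In terms of singular values, $\|\Gamma(T)\|=\prod_k\max(1,\sigma_k(T))$. Since $\sigma_k(T+E)\le\|T\|+\sigma_k(E)$,
$$\|T\|\le1\quad\Longrightarrow\quad\|\Gamma(T+E)\|\le\exp\|E\|_1. \tag{1}$$

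**Lemma 2.** If $\Gamma(\operatorname{sign}h)$ is within $\varepsilon$ in operator norm of a PEPO of bond dimension $\chi$, then $\chi_\varepsilon(\Psi(h))\le\chi$.

*Proof.* Write $\operatorname{sign}h=I-2P$. On $\mathcal H\oplus\mathcal H$, conjugating $I\oplus\operatorname{sign}h$ by the on-site Hadamard matrix gives the unitary
$$\begin{pmatrix}I-P&P\\P&I-P\end{pmatrix}.$$
It maps $0\oplus\mathcal H$ onto $\operatorname{ran}P\oplus\ker P$. Its second quantization therefore maps the product state "first copy empty, second copy full" to $\Psi(h)\otimes\Psi'$, for a unit vector $\Psi'$. So some PEPS $\Phi$ of bond dimension $\chi$ is within $\varepsilon$ of $\Psi(h)\otimes\Psi'$.

Expand the second copy in occupation states $y$:
$$\sum_y\|\Phi_y-\Psi'_y\,\Psi(h)\|^2\le\varepsilon^2\sum_y|\Psi'_y|^2 .$$
Some $y$ with $\Psi'_y\ne0$ must satisfy $\|\Phi_y/\Psi'_y-\Psi(h)\|\le\varepsilon$. Projection onto $y$ is on-site and does not increase the bond dimension. ∎

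## 3. Drawing a multiscale network on the lattice

A *level-$i$ cube* is a dyadic cube of side $2^i$, where $0\le i\le J$. Two cubes are *linked* if they are parent and child, or if they have the same level and are at most three steps apart.

A *multiscale network* is a tensor network whose nodes are assigned to cubes so that every wire joins nodes in linked cubes. The open legs of site $x$ attach to nodes assigned to $\{x\}$.

The *size* of a node is the total number of bits on its legs. The *width* of the network is the largest size. If $s_i$ is the largest total size of the nodes assigned to one level-$i$ cube, the *cost* is
$$\sum_i 2^{-i(d-1)}s_i .$$
Cost is subadditive when networks are joined.

**Lemma 3.** A multiscale network of width $W$ and cost $\kappa$ equals a PEPO with $O(W+\kappa+\log N)$ bits per edge.

*Proof.* We place the nodes from the top level down. Each cube *holds* its own nodes and those handed down by its parent. It hands them on one at a time, each to the child that has so far received the least total size. Every node $v$ ends at a site $x(v)$.

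If $t_i$ is the largest total size held by a level-$i$ cube, then $t_i\le s_i+2^{-d}t_{i+1}+W$. Since $d\ge2$, the sum $\sigma=\sum_i2^{-i(d-1)}t_i$ satisfies $\sigma\le\kappa+\sigma/2+2W$. Thus $\sigma\le2\kappa+4W$.

Split all wires into one-bit strands and route the strands independently. For a strand from $v$ to $v'$, list the cubes that hold $v$ in increasing order, followed by those that hold $v'$ in decreasing order. Choose an independent uniform point in each listed cube. Join consecutive points by a shortest path that corrects the coordinates in order. This gives a walk from $x(v)$ to $x(v')$.

Consider a segment that starts in a level-$i$ cube. It can use a given edge only if the edge is within $O(2^i)$ of that cube. It does so with probability $O(2^{-i(d-1)})$, because $d-1$ independent uniform coordinates must match. Hence the expected number of strands using the edge is $O(\sigma)$.

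Erase loops, so that the load on an edge is a sum of independent indicators. The load reaches $t$ with probability at most $2^{-t}$ once $t$ is at least six times its mean. A union bound over the $dN$ edges gives a routing with all loads $O(\sigma+\log N)$. Finally, merge the nodes at each site. ∎

## 4. From off-diagonal blocks to tensor networks

Two cubes of the same level *touch* if they are at most one step apart. Let $\operatorname{far}Q$ be the union of the cubes of the level of $Q$ that do not touch $Q$. Define
$$\tau_i(T)=\max_{Q\text{ of level }i}\ \max\bigl(\|T_{\operatorname{far}Q,\,Q}\|_1,\ \|T_{Q,\,\operatorname{far}Q}\|_1\bigr).$$

**Theorem 4.** Let $T$ be a contraction on $\ell^2(\Lambda;\mathbb C^m)$, where $J\ge0$, and let $0<\delta\le\frac12$. Let $L\ge m+\log(N/\delta)$ be an integer such that
$$\tau_i(T)\le \frac{L\,2^{i(d-1)}}{(i+1)^7}\qquad\text{for all } i. \tag{2}$$
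Then $\Gamma(T)$ is within $\delta$ in operator norm of a multiscale network of width and cost $O(L)$. The constants depend only on $d$.

*Proof.* A *hop* $a\to b$ is an ordered pair of modes. For a set $F=\{a_1\to b_1,\dots,a_k\to b_k\}$ of hops with distinct sources and distinct targets, put
$$T_F=\Bigl(\prod_l T_{b_la_l}\Bigr)\,|e_{b_1}\wedge\dots\wedge e_{b_k}\rangle\langle e_{a_1}\wedge\dots\wedge e_{a_k}| .$$
Then $\Gamma(T)=\sum_FT_F$.

A hop *leaves* $Q$ if it goes from $Q$ to $\operatorname{far}Q$. It *enters* $Q$ if it goes from $\operatorname{far}Q$ to $Q$. A hop that leaves or enters a level-$i$ cube also leaves every cube of level at most $i$ containing its source, and enters every such cube containing its target. Set
$$c_i=\Bigl\lceil\frac L{i+1}\Bigr\rceil,\qquad u_i=\Bigl\lceil\frac{100\cdot2^{i(d-1)}}{(i+1)^4}+3(i+1)^3\Bigr\rceil,\qquad p_i=u_ic_i,\qquad \eta_i=\frac1{(i+1)^2}.$$
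By (2),
$$\eta_ip_i\ge100\,\tau_i+3L. \tag{3}$$
Call $F$ *admissible* if at most $p_i$ of its hops leave, and at most $p_i$ enter, each level-$i$ cube. Let $\widetilde\Gamma$ be the sum of $T_F$ over admissible $F$.

**Step 1: $\|\Gamma(T)-\widetilde\Gamma\|\le\delta$.**

Each cube gives two constraints, one for leaving and one for entering. For a constraint $\alpha$, write $i(\alpha)$ for its level and $n_\alpha(F)$ for the number of hops it counts. For a set $\mathcal A$ of constraints, let $\Gamma_{\mathcal A}$ be the sum of $T_F$ over those $F$ that violate every constraint in $\mathcal A$. Inclusion–exclusion gives
$$\widetilde\Gamma=\sum_{\mathcal A}(-1)^{|\mathcal A|}\Gamma_{\mathcal A},\qquad\Gamma_\emptyset=\Gamma(T).$$

Fix $\mathcal A$. Form $T(z)$ by multiplying $T_{ba}$ by $z_\alpha$ for each $\alpha\in\mathcal A$ that counts $a\to b$. Then
$$\Gamma(T(z))=\sum_FT_F\prod_{\alpha\in\mathcal A}z_\alpha^{n_\alpha(F)}.$$
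Take $|z_\alpha|=e^{\eta_{i(\alpha)}}$. Pass from $T$ to $T(z)$ by inserting the variables one at a time, in order of increasing level.

Suppose $\alpha$ is the leaving constraint of a level-$i$ cube $Q$. Inserting $z_\alpha$ adds $z_\alpha-1$ times the current $(\operatorname{far}Q,Q)$ block. Only variables of level at most $i$ have been inserted so far. On this block, whether such a variable multiplies an entry depends only on the source or only on the target. The block is therefore $D_1T_{\operatorname{far}Q,Q}D_2$, with diagonal matrices $D_1,D_2$ of norm at most $e^{\pi^2/6}$. Entering constraints are symmetric. Since $(1+e)e^{\pi^2/3}<100$,
$$\|T(z)-T\|_1\le100\sum_{\alpha\in\mathcal A}\tau_{i(\alpha)}.$$

Use (1) and Cauchy's estimate on the coefficients of $\Gamma(T(z))$, and sum over all exponents $n_\alpha>p_{i(\alpha)}$. With $\sum_{k>p}e^{-\eta k}\le e^{-\eta p}/\eta$ and (3), this gives
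$$\|\Gamma_{\mathcal A}\|\le\prod_{\alpha\in\mathcal A}(i(\alpha)+1)^2e^{-3L}.$$
There are $2N2^{-id}$ constraints of level $i$. The factors on the right therefore sum, over all constraints, to at most $6Ne^{-3L}\le\delta/2$. Hence $\|\Gamma(T)-\widetilde\Gamma\|\le e^{\delta/2}-1\le\delta$.

**Step 2: $\widetilde\Gamma$ is exactly a multiscale network of width and cost $O(L)$.**

A *slot* of a level-$i$ cube $Q$ is a wire carrying the states of at most $c_i$ particles in the $m2^{id}$ modes of $Q$. Since $i\le J\le L$, its dimension is
$$\sum_{k\le c_i}\binom{m2^{id}}k\le2^{idc_i}(1+2^{-id})^{m2^{id}}\le2^{2dL}e^m .$$
So a slot has $O(L)$ bits. Every gate below acts on $O(1)$ slots. Every gate also acts on a wedge monomial factor by factor, keeping the order of the factors, so no extra signs arise.

*Registers.* A register of $Q$ receives $O(u_i)$ slots and returns $u_i$ slots. It passes on the same particles if there are at most $p_i$ of them, and gives zero otherwise.

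To build it, use the two-slot gate that moves as many particles as fit from the second slot to the first, choosing them by a fixed ordering of the modes. On occupation counts this is a merge-and-split comparator. Any sorting network remains correct for blocks of equal capacity when its comparators are replaced by merge-and-split [15]. Batcher's network thus packs all particles into the initial slots, using $O(u_i\log^2u_i)=O(u_i(i+1)^2)$ gates. Then project all slots after the first $u_i$ onto the vacuum.

*The circuit.* Give each cube an up-register and a down-register. To *branch* a slot along maps $A_1,\dots,A_r$ means to apply $\Gamma$ of the map $v\mapsto A_1v\oplus\dots\oplus A_rv$, which produces $r$ slots.

1. The input at a site $x$ fits in one slot, since $m\le L$. Branch it along the identity to the up-register of $\{x\}$, and along $T_{yx}$ to each touching site $y$.
2. Branch each slot returned by the up-register of $Q$ along the inclusion to the up-register of its parent, if there is one, and along $T_{Q'Q}$ to the down-register of each $Q'$ that does not touch $Q$ but whose parent touches the parent of $Q$. A slot sent to the parent is divided into two by a fixed rule, which is possible because $c_i\le2c_{i+1}$.
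3. Branch each slot returned by the down-register of a cube of positive level along the coordinate projections to the down-registers of its children.
4. At each site, output the wedge product of the slots from its down-register and those sent directly in item 1.

*Correctness.* Expand the circuit on a basis monomial. A term chooses a route from input to output for each particle, and the routes determine which slots the particles occupy. Routes correspond bijectively to hops. A hop between touching sites goes directly, and any other hop crosses at the highest level at which its two cubes do not touch. The weight of the route is $T_{ba}$.

Terms with a repeated target vanish in the wedge product. In every other term, the particles in the up-register of $Q$ are exactly the hops leaving $Q$, and those in the down-register are the hops entering $Q$. The circuit therefore equals $\widetilde\Gamma$.

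*Size.* Assign each gate to its cube. Wires join linked cubes, and the width is $O(L)$. Since $u_{i\pm1}=O(u_i)$, each register does receive $O(u_i)$ slots. The cost is
$$O(L)\sum_i2^{-i(d-1)}u_i(i+1)^2=O(L)\sum_i\Bigl(\frac1{(i+1)^2}+\frac{(i+1)^5}{2^{i}}\Bigr)=O(L).\qquad∎$$

## 5. Low-rank updates: proofs of (b) and (c)

In this section, rational functions have no poles on $\mathbb R\cup\{\infty\}$. Such a function of degree $q\ge1$ is a product of $q$ factors $\alpha+\beta/(x-z)$ with $z\notin\mathbb R$.

The next lemma is the rank statement behind the exactness theorem [1, Theorem 3.3]. Its rank-one case is due to Bernstein and Van Loan [2].

**Lemma 5.** For Hermitian $A,D$ and $r$ of degree $q$,
$$\operatorname{rank}\bigl(r(A+D)-r(A)\bigr)\le q\operatorname{rank}D.$$

*Proof.* For one factor this follows from the resolvent identity. Telescope over the $q$ factors. ∎

**Lemma 6.** If $h$ has range $R$ and $r$ has degree $q$, then $\Gamma(r(h))$ is exactly a PEPO with $O(q)$ bits per edge.

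*Proof.* It suffices to treat one factor $A=\alpha+\beta(h-z)^{-1}$. The Grassmann kernel of $\Gamma(A)$ is
$$e^{\bar\psi A\psi}=\frac1{\det(h-z)}\int d\bar\xi\,d\xi\ \exp\bigl(\alpha\bar\psi\psi+\beta\bar\psi\xi+\bar\xi\psi-\bar\xi(h-z)\xi\bigr).$$
The integrand is a product of on-site factors and factors $1-h_{ab}\bar\xi_a\xi_b$. Each of the latter is a one-bit wire between sites at distance at most $R$. Route these wires along shortest paths and do the integrals on-site. ∎

We use approximants of Newman's type. Let $K=\lceil\log(2/\Delta)\rceil$ and put
$$g(x)=\prod_{j=0}^{K-1}\frac{2^{-j}-x}{2^{-j}+x},\qquad r_s=\frac{1+\mathrm i\,g^s}{1-\mathrm i\,g^s}\quad(s\ge1).$$
For $x\in[\Delta,1]$, every factor of $g$ has modulus at most 1, and one has modulus at most $\frac13$. Also $g(-x)=1/g(x)$. So $r_s$ has degree $sK$, has modulus 1 on $\mathbb R\cup\{\infty\}$, and satisfies
$$|r_s(x)-\operatorname{sign}x|\le2\cdot3^{-s}\qquad(\Delta\le|x|\le1). \tag{4}$$

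**Proof of (b).** We implement a coarse approximant exactly and compress the remainder. Put $t=\lceil7\log(J+1)\rceil$ and
$$T=\operatorname{sign}(h)\,r_t(h)^{-1}=I+\sum_{s\ge t}f_s(h),\qquad f_s=\frac{r_{s+1}-r_s}{r_t}.$$
The matrix $T$ is unitary. The function $f_s$ has degree at most $4sK$, and $\|f_s(h)\|\le3^{1-s}$ by (4).

For a level-$i$ cube $Q$, the matrix $h$ differs from $h_{QQ}\oplus h_{Q^cQ^c}$ by an update of rank $O(2^{i(d-1)})$. Any function of the latter matrix is block diagonal. By Lemma 5, the off-diagonal blocks of $f_s(h)$ have rank $O(sK2^{i(d-1)})$. Therefore
$$\tau_i(T)\le O(K2^{i(d-1)})\sum_{s\ge t}s3^{-s}=O\bigl(K2^{i(d-1)}2^{-t}\bigr).$$
By the choice of $t$, condition (2) holds with $L=O(K+\log(N/\varepsilon))$. Theorem 4 and Lemma 3 approximate $\Gamma(T)$ within $\varepsilon$ by a PEPO with $O(L)$ bits.

The unitary $\Gamma(r_t(h))$ needs $O(tK)=O(K\log\log N)$ bits by Lemma 6. Multiply the two PEPOs and apply Lemma 2. ∎

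**Proof of (c).** Section 6 approximates $\Gamma(\operatorname{sign}h_0)$ with $O(\log(N/\varepsilon))$ bits. It remains to treat $\Gamma(T)$ for the unitary $T=\operatorname{sign}(h)\operatorname{sign}(h_0)$.

By Lemma 5 and (4), $T-I$ is within $4\cdot3^{-s}$ of a matrix of rank at most $sK\rho$. Since $T-I$ is normal, its eigenvalues $\lambda_k$ satisfy
$$\sum_k|\lambda_k|^{1/2}\le K\rho\sum_{s\ge0}2\cdot3^{-s/2}\le5K\rho.$$
Let $\hat n_k$ be the number operators of an orthonormal eigenbasis. Then
$$\Gamma(T)=\prod_k(1+\lambda_k\hat n_k)=\sum_A\lambda_A\hat n_A,$$
where $\lambda_A$ and $\hat n_A$ are products over $k\in A$.

Keep the terms with $|\lambda_A|^{1/2}\ge\gamma:=\varepsilon e^{-5K\rho}$. The others have total norm at most $\gamma\prod_k(1+|\lambda_k|^{1/2})\le\varepsilon$.

A linear combination of creation operators, or of annihilation operators, has bond dimension 2 along a path through all sites. So $\hat n_A$ has bond dimension at most $4^{|A|}$, and the kept sum has bond dimension at most
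$$\gamma^{-1}\sum_A4^{|A|}|\lambda_A|^{1/2}\le\varepsilon^{-1}e^{25K\rho}.$$
Multiply the two PEPOs, replace $\varepsilon$ by $\varepsilon/3$, and apply Lemma 2. ∎

## 6. Periodic systems: proof of (a)

Let $\mathbb T=\mathbb R^d/\mathbb Z^d$. The Fourier transform identifies $\mathcal H$ with the $\mathbb C^m$-valued functions on the momenta $n^{-1}\mathbb Z^d/\mathbb Z^d\subset\mathbb T$. A matrix function on $\mathbb T$ acts on $\mathcal H$ by multiplication.

**Theorem 7.** Let $S$ be a function from $\mathbb T$ to the $m\times m$ contractions. Suppose there are a nonempty closed set $Z\subset\mathbb T$ and a constant $A$ such that:

1. for each $0<r\le1$, the set $Z$ is covered by $Ar^{1-d}$ balls of radius $r$;
2. off $Z$, the function $S$ is $C^{2d}$ and $\|\partial^\alpha S(k)\|\le A\operatorname{dist}(k,Z)^{-|\alpha|}$ for $|\alpha|\le2d$.

Then $\Gamma(S)$ is within $\varepsilon$ of a PEPO with $O(\log(N/\varepsilon))$ bits per edge. The constant depends only on $d,m,A$.

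### Theorem 7 implies (a)

We use two facts about semialgebraic families.

- (Gromov's inequality, in the form of [16, Proposition 2.4].) Let $\phi_a$ be a semialgebraic family of functions on $(-1,1)^d$, bounded by 1, and fix $p$. There is a semialgebraic family of relatively closed sets $Z_a$ of dimension less than $d$, off which $\phi_a$ is $C^p$. For $|\alpha|\le p$ one has $|\partial^\alpha\phi_a(u)|\le C(d,p)r^{-|\alpha|}$ whenever the ball $B(u,r)$ lies in $(-1,1)^d\setminus Z_a$.
- The members of such a family $Z_a$ are covered by $O(r^{1-d})$ balls of radius $r$, uniformly in $a$ [17].

The symbol $\hat h(k)$ of $h$ is a Hermitian trigonometric polynomial of degree at most $R$. Divide $\mathbb T$ into $2^d$ cubes of side $\frac12$. On the cube with centre $k^0$, use the coordinates $u_l=\tan\pi(k_l-k_l^0)$. This change of variables and its inverse have bounded derivatives, and $\hat h$ is rational in $u$.

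The real and imaginary parts of the entries of $S=\operatorname{sign}\hat h$ are therefore bounded by 1 and semialgebraic, jointly in $u$ and the coefficients of $\hat h$. Let $Z$ consist of their exceptional sets for $p=2d$, together with the faces of the cubes. The hypotheses of Theorem 7 hold with $A=A(d,m,R)$, and Lemma 2 gives (a).

### Proof of Theorem 7

We factor $S$ exactly into contractions, each nearly local on its own length scale.

**Channels.** The only *box* of level 0 is $\mathbb T$. For $1\le j\le J$, the boxes of level $j$ are the half-open cubes in $\mathbb T$ of side $2^{-j}$ with corners in $2^{-j-1}\mathbb Z^d$.

The *channel* of a level-$j$ box $B$ is the space of functions on the momenta in $B$. The unitary map
$$f\longmapsto(2^{jd}/N)^{1/2}\sum_{k\in B}f(k)e^{2\pi\mathrm ik\cdot x},\qquad x\in2^j\mathbb Z^d/n\mathbb Z^d, \tag{5}$$
realizes it with $m$ modes in each level-$j$ cube of $\Lambda$.

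Call a function *$j$-smooth* if its derivatives of order $l\le2d$ are $O(2^{jl})$. Let $a$ be $j$-smooth and supported in $B\cap B'$, where $B$ has level $j$ and $B'$ has level $j'\in\{j,j+1\}$. Multiplication by $a$, from channel $B$ to channel $B'$, has the kernel
$$\frac{2^{(j+j')d/2}}N\sum_ka(k)e^{2\pi\mathrm ik\cdot(x'-x)}=O\bigl((1+2^{-j}|x'-x|)^{-2d}\bigr). \tag{6}$$
To see the bound, note that the sum has $O(N2^{-jd})$ terms, and sum by parts $2d$ times in the coordinate in which $x'-x$ is largest. Each difference of $a$ gains a factor $O(2^j/n)$, and each summation costs $O(n/|x'-x|)$.

**Cutoffs.** For each level-$j$ box choose $j$-smooth functions $0\le\omega_B,\zeta_B\le1$ supported in $B$. Require that $\zeta_B=1$ on $\operatorname{supp}\omega_B$, and that $\sum_B\omega_B^2=1$ at each level. At level 0 both functions equal 1.

By mollification, choose $j$-smooth functions $0\le\varphi_j\le1$ that equal 1 where $\operatorname{dist}(k,Z)\le2^{-j}$ and vanish where $\operatorname{dist}(k,Z)\ge2^{1-j}$. Put
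$$a_j=\sin\frac{\pi\varphi_j}2,\qquad b_j=\cos\frac{\pi\varphi_j}2,\qquad G_j=\{k:\operatorname{dist}(k,Z)\le2^{2-j}\}.$$
Then $a_j^2+b_j^2=1$, the function $a_j$ is supported in $G_{j+1}$, and $b_{j+1}b_j=b_j$. By hypothesis 2, $b_{j+1}S$ is $j$-smooth.

A level-$j$ box is *active* if it meets $G_j$. By hypothesis 1 there are $O(2^{j(d-1)})$ active boxes. Let $E_j$ be the direct sum of their channels, and let $V_jf=(\omega_Bf)_B\in E_j$. Note that $G_0=\mathbb T$, $E_0=\mathcal H$ and $V_0=I$.

**The factorization.** Fix $j<J$. Let $E_j'$ contain one copy of channel $B$ for each intersecting pair $(B,B')$ of active boxes of levels $j$ and $j+1$. Define $X_j:E_j\to E_j\oplus E_j'$, $Y_j:E_j'\to E_{j+1}$ and $D_j:E_j\to E_j$ by
$$(X_jv)_B=\zeta_Bb_jv_B,\qquad (X_jv)_{B,B'}=\zeta_Ba_j\omega_{B'}v_B,$$
$$(Y_jv)_{B'}=\zeta_{B'}\sum_B\omega_Bv_{B,B'},\qquad (D_jv)_B=\zeta_Bb_{j+1}Sv_B.$$
All three are contractions. For $Y_j$ this is the Cauchy–Schwarz inequality at each momentum.

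Put $C_j=(I\oplus Y_j)X_j$. On $G_j$, the functions $\omega_B^2$ of the active level-$j$ boxes sum to 1. So for $f$ supported in $G_j$, any $f_1$, and $f_2$ supported in $G_{j+1}$,
$$C_jV_jf=(V_jb_jf,\ V_{j+1}a_jf),\qquad C_j^*(V_jf_1,\ V_{j+1}f_2)=V_j(b_jf_1+a_jf_2). \tag{7}$$

Let $M_J$ be multiplication by $S$ on each active level-$J$ channel, and set
$$M_j=C_j^*(D_j\oplus M_{j+1})C_j.$$
We claim that $M_jV_jf=V_jSf$ for $f$ supported in $G_j$. This is clear for $j=J$. If it holds for $j+1$, then (7) gives
$$M_jV_jf=C_j^*(V_jSb_jf,\ V_{j+1}Sa_jf)=V_j(b_j^2+a_j^2)Sf=V_jSf.$$
In particular $M_0=S$.

**Compression.** Each of $X_j,Y_j,D_j,Y_j^*,X_j^*$ is a direct sum of $O(2^{j(d-1)})$ *blocks*. A block is a contraction between $O(1)$ channels. There are $O(N)$ blocks in total. Let $\delta=\varepsilon/(C_1N)$ with $C_1$ a large constant, and let $L=\lceil\log(N/\delta)\rceil$, so that $L\ge J$.

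Group the blocks of each of these maps into $O(1+2^{j(d-1)}/L)$ *batches* of at most $L$ blocks. View a batch as a contraction on the coarse torus whose sites are the level-$(j+1)$ cubes. It has $O(L)$ modes per site. If the input and output counts differ, pad with modes fixed to the vacuum.

The trace norm is at most the sum of the moduli of the entries. By (6), a batch therefore has
$$\tau_i=O\Bigl(L\,2^{id}\sum_{r>2^i}r^{d-1}r^{-2d}\Bigr)=O(L).$$
Since $(i+1)^7=O(2^{i(d-1)})$, Theorem 4 applies with a constant multiple of $L$. It approximates $\Gamma$ of the batch within $\delta$ by a network of width and cost $O(L)$ on the coarse torus. Viewed on $\Lambda$, all levels rise by $j+1$, so the cost becomes $O(L2^{-j(d-1)})$.

Join these networks according to the factorization of $M_0$. Each mode of an intermediate channel is a one-bit wire from the batch that produces it to the batch that consumes it. Its two ends lie in the same cube or in a parent and child. The physical legs attach through identity nodes of level 0. The operator $\Gamma(M_J)$ consists of $O(2^{J(d-1)})$ nodes of size $O(1)$ in the top cube, and so has cost $O(1)$.

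The joined network has width $O(L)$ and cost
$$O(1)+\sum_{j<J}O\Bigl(1+\frac{2^{j(d-1)}}L\Bigr)\,O\bigl(L2^{-j(d-1)}\bigr)=O(L+J)=O(L).$$
We have replaced $O(N)$ contractions in a product by $\delta$-approximations. The total error is at most $(1+\delta)^{O(N)}-1\le\varepsilon$. Lemma 3 completes the proof. ∎

## 7. General sizes, optimality and consequences

### Arbitrary $n$

Let $n'=2^J\in[n,2n)$, and let $\Lambda'$ be the torus of side $n'$. Place a point $x\in\mathbb R^d/n\mathbb Z^d$ at the site $\lfloor xn'/n\rfloor$ of $\Lambda'$. The map $y\mapsto\lceil yn/n'\rceil$ returns each site of $\Lambda$ to itself, has bounded fibres, and sends neighbours to equal or neighbouring sites. A network on $\Lambda'$ therefore gives one on $\Lambda$ with $O(1)$ times as many bits per edge.

For (b), move $h$ to $\Lambda'$ and extend it by the identity on the unused sites.

For Theorem 7, keep the level-0 channel. For $j\ge1$, put $q=n'/2^j$ and replace (5) by
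$$\mathcal Ff(x)=q^{-d/2}\sum_{k\in B}f(k)e^{2\pi\mathrm ik\cdot x},\qquad x\in(n/q)\mathbb Z^d/n\mathbb Z^d,$$
using a fixed lift of $B$ to $\mathbb R^d$. The box contains at most $q$ consecutive momenta in each direction, so $\mathcal F^*\mathcal F=I$. Replacing each map $a$ between channels by $\mathcal F'a\mathcal F^*$ thus preserves products and norms.

Different lifts contribute only phases to the kernels, so the decay bound (6) persists. Each level-$j$ cube of $\Lambda'$ contains at most one sample point of a level-$j$ channel. The rest of the proof is unchanged. The proof of (c) did not use dyadic cubes. This completes the proof of Theorem 1.

### Polynomial growth is necessary

**Proposition 8.** For $\hat h(k)=-\sum_l\cos2\pi k_l-\mu$ with $|\mu|<d$, there is $c>0$ such that $\chi_{1/2}(\Psi(h))\ge n^c$ for all large $n$.

*Proof.* This is a robust form of the entropy bound of [8]. Let $A=\{x:0\le x_1<\lfloor n/2\rfloor\}$ and let $P$ be the projector onto the occupied modes. The Schmidt weights across $A$ are the probabilities of independent Bernoulli variables whose parameters $\nu$ are the eigenvalues of $P_{AA}$. Their entropy satisfies
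$$\mathcal S\ge\sum\nu(1-\nu)=\|P_{A^cA}\|_F^2.$$
For a positive fraction of the transverse momenta, the occupied $k_1$ form an arc whose filling $\theta$ is bounded away from 0 and 1. Each such momentum contributes at least $\sum_{1\le r\le n/2}\sin^2(\pi\theta r)/(\pi^2r)=\Omega(\log n)$. So $\mathcal S=\Omega(n^{d-1}\log n)$.

The logarithm of a random Schmidt weight has variance $O(N)=o(\mathcal S^2)$. By Chebyshev's inequality, any $M$ weights sum to at most $M2^{-\mathcal S/2}+o(1)$. A PEPS of bond dimension $\chi$ has Schmidt rank $M\le\chi^{2n^{d-1}}$, and error $\frac12$ requires the largest $M$ weights to sum to at least $\frac34$. Hence $\log\chi=\Omega(\log n)$. ∎

### A power law for the energy density

**Corollary 9.** For each finite-range periodic model there is $c>0$ such that, as $n\to\infty$, PEPS of bond dimension $\chi$ attain the ground energy per site up to $O(\chi^{-c})$.

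*Proof.* Tile $\Lambda$ by cubes of side $\ell$, leaving leftover sites empty. On each cube place the normalized PEPS from (a) for the torus of side $\ell$, with $\varepsilon=1/\ell$. Reroute its wrap-around bonds inside the cube. The bond dimension is $\ell^{O(1)}$.

The many-body Hamiltonian differs in norm from the sum of the periodic block Hamiltonians by $O(N/\ell+\ell n^{d-1})$. The limiting energy error per site is therefore $O(1/\ell)$. ∎

Unlike the numerical ansatz in [9], these PEPS are non-Gaussian and have a unit cell that grows with $\chi$.

### Pairing terms

Theorem 1 extends to superconducting Hamiltonians $\frac{\mathrm i}4\sum A_{pq}\gamma_p\gamma_q$ with a unique ground state, with its hypotheses imposed on $h=\mathrm iA$. Add a second copy with Majorana operators $\gamma'_p$ and put $c_p=(\gamma_p+\mathrm i\gamma_p')/2$, which is an on-site change of variables. The doubled Hamiltonian is $\sum\mathrm iA_{pq}c_p^\dagger c_q$, and its ground state is two copies of the original one. Apply Theorem 1, then remove the second copy as in the proof of Lemma 2.
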